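# A proof of the $\mathbb Z_2$ and $\mathbb Z_p$ periodicity conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if the mod $p$ cohomology ring of a space is periodic, then its minimal period divides $4$ for $p=2$ and divides $2(p-1)$ for odd $p$. This settles the two periodicity conjectures stated by Harper and Kennard. We deduce a finite-range version, with applications to manifolds of positive sectional curvature.

## 1. Introduction

Fix a prime $p$. Cohomology has coefficients in $\mathbb F=\mathbb F_p$. Let $H$ be a graded-commutative algebra with $H^0=\mathbb F$. A class $x\in H^k$, with $k\ge1$, *induces periodicity through degree $c$* if multiplication by $x$ is a bijection $H^i\to H^{i+k}$ whenever $i\ge0$ and $i+k\le c$. If this holds with $c=\infty$, we call $H$ *periodic* and $k$ a *period*.

Harper and Kennard [HK, Conjectures 1.5 and 1.6], following Kennard [K1, Conjecture 6.3], conjectured the following statement. It is our main result.

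**Theorem A.** *Let $X$ be a path-connected space such that $H^*(X;\mathbb F_p)$ is periodic, with minimal period $k$.*

1. *If $p=2$, then $k\in\{1,2,4\}$.*
2. *If $p$ is odd, then $k=2\lambda$ for a divisor $\lambda$ of $p-1$.*

There is no assumption on the fundamental group or the Betti numbers. All the listed periods occur, for $\mathbb{RP}^\infty$, $\mathbb{CP}^\infty$, $\mathbb{HP}^\infty$ and $B(\mathbb Z/p\rtimes\mathbb Z/\lambda)$.

**Previous results.**

- The case $H^*X=\mathbb F[x]$ is due to Adams [A] for $p=2$, and to Liulevicius [Li] and Shimada–Yamanoshita [SY] for odd $p$. Swan [Sw] treated classifying spaces of finite groups.
- Kennard [K1] proved that $k=2^a$ for $p=2$, and that $k=2\lambda p^a$ with $\lambda\mid p-1$ for odd $p$. He deduced the rational four-periodicity theorem, later refined by Nienhaus [N]. Rational four-periodicity underlies the results on Hopf's conjecture with torus symmetry in [KWW, N, NW].
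- Kennard [K2, Lemma 3.3] excluded the minimal period $2p$, for odd $p$, on closed simply connected manifolds of odd dimension at least $2p^2$.
- Harper and Kennard [HK] proved (1) assuming $Sq^{k/2}x=0$. For odd $p$ they excluded $a\ge1$ assuming $H^{2(p-1)p^{a-1}}X=0$, or more generally that certain Steenrod powers vanish on $x$.

Our proof also gives a result in a finite range. Put $g_2(k)=\gcd(k,4)$, and $g_p(k)=\gcd(k,2(p-1))$ for odd $p$.

**Theorem B.** *For all $k$ and $p$ there is a constant $c(k,p)$ with the following property. If $X$ is path-connected and a class of degree $k$ induces periodicity in $H^*X$ through degree $c\ge c(k,p)$, then so does a class of degree $g_p(k)$.*

As in [K1], a closed $n$-manifold is *$k$-periodic mod $p$* if multiplication by some $x\in H^k$ is surjective on $H^i$ for $0\le i<n-k$ and injective for $0<i\le n-k$. Here $x=0$ is allowed.

**Corollary C.** *Let $M^n$ be closed, simply connected and $k$-periodic mod $2$. If $n$ is sufficiently large in terms of $k$, then $M$ has the mod $2$ cohomology ring of*
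$$S^n,\quad \mathbb{CP}^{n/2},\quad \mathbb{HP}^{n/4},\quad S^2\times\mathbb{HP}^{(n-2)/4}\quad\text{or}\quad S^3\times\mathbb{HP}^{(n-3)/4}.$$

**Corollary D.** *Let $M^n$ be closed, simply connected and of positive sectional curvature. Suppose it contains two closed, connected, totally geodesic submanifolds that intersect transversely, of codimensions $1\le k_1\le k_2$ with $k_1+4k_2\le n$.*

1. *If $n$ is sufficiently large in terms of $k_1$, the conclusion of Corollary C holds.*
2. *If $g_p(k_1)\le2$, and $n$ is odd and sufficiently large in terms of $k_1$ and $p$, then $M$ is a mod $p$ homology sphere.*

The constant $c(k,p)$ comes from a compactness argument and is not explicit. We do not obtain the sharp degree ranges proposed in the truncated versions of the conjectures in [K1, HK].

**Method.** Our argument has parallels with two ideas in [K2]. The first, from its Section 3, is that a surplus factor of $p$ in the period is detected by a second-order obstruction, once periodicity has been used to kill the groups that could cancel it. The second, from its Section 5, is to divide by a circle action and read off restrictions on finite groups.

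Here the group is $B\mathbb Z/p$, and it acts on a component of $\operatorname{Map}(B\mathbb Z/p,X)$. Dividing by this action is a technique of Aguadé, Broto and Notbohm [ABN]. Group theory forces a certain second-order class to be nilpotent (Section 5). If the period is too large, periodicity forces all its powers to be nonzero (Section 6).

## 2. Tools

Let $C=\mathbb Z/p$ and $P=H^*BC$. For $p=2$ we have $P=\mathbb F[t]$ with $|t|=1$. For odd $p$ we have $P=\Lambda(s)\otimes\mathbb F[t]$ with $t=\beta s$ and $|t|=2$. Write $\mathcal P$ for the total Steenrod power, or the total square if $p=2$.

For an elementary abelian $p$-group $V$, let $S_V$ be $H^*BV$ modulo nilpotent elements. It is the polynomial algebra on the linear forms $v\in\operatorname{Hom}(V,\mathbb F)$, and $\mathcal Pv=v+v^p$.

Let $\mathcal U$ and $\mathcal K$ be the categories of unstable modules and unstable algebras over the Steenrod algebra. A space is *$p$-finite* if it has finitely many components, each with finitely many nonzero homotopy groups, all finite $p$-groups. We use the following published results.

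- **(T1)** The left adjoint $T$ of $P\otimes-$ on $\mathcal U$ is exact and commutes with tensor products and colimits. It is also left adjoint to $P\otimes-$ on $\mathcal K$. We have $T\mathbb F[t]=\prod_{c\in\mathbb F}\mathbb F[t]$, with unit $t\mapsto(ct\otimes1+1\otimes t)_c$. See [La, Sc].
- **(T2)** For $p$-finite $Y$, the natural maps $TH^*Y\to H^*\operatorname{Map}(BC,Y)$ and $[BV,Y]\to\operatorname{Hom}_{\mathcal K}(H^*Y,H^*BV)$ are bijections. See [La, Mo].
- **(T3)** A homogeneous element of an unstable algebra is nilpotent if it is killed by every $\mathcal K$-map to every $H^*BV$. See [HLS, Sc].
- **(S)** A nonzero homogeneous $y\in S_V$ of positive degree that divides $\mathcal Py$ is a product of linear forms. See [Se].
- **(M)** If a connected simplicial group $G$ acts on $Z$, then $H^*(EG\times_GZ)\cong\operatorname{Ext}_{C_*G}(\mathbb F,C^*Z)$, naturally in $Z$. When $Z$ is a point, this is a ring isomorphism. This is Moore's theorem; see [FHT].

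Ext over a differential graded algebra is always graded by total degree.

A *pro-$p$ space* $Y=\{Y_\alpha\}$ is an inverse system of $p$-finite Kan complexes over a directed set. We put $H^*Y=\varinjlim H^*Y_\alpha$.

**Lemma 1.** *Given spaces $X_1,X_2,\dots$ and an ultrafilter $\omega$ on $\mathbb N$, there is a pro-$p$ space whose cohomology ring is the degreewise ultraproduct of the rings $H^*X_i$. In particular, the cohomology ring of any space is that of a pro-$p$ space.*

*Proof.* The $p$-finite spaces form an essentially small $\infty$-category closed under finite homotopy limits. The functor
$$S\longmapsto\operatorname*{hocolim}_{I\in\omega}\ \prod_{i\in I}\operatorname{Map}(X_i,S)$$
preserves these limits, because the colimit is filtered. It is therefore represented by a pro-object, which can be indexed by a directed set and made strict [Lu, §§5.3 and 4.2.4]. Evaluate on the spaces $K(\mathbb F,j)$ and the cup product maps between them, and take $\pi_0$. For the last statement, use a principal ultrafilter. ∎

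**Lemma 2** (cf. [K1]). *Suppose $x\in H^k$ induces periodicity through degree $c\ge2k$, and $x=yz$ with $|y|>0$. Then $y$ induces periodicity through degree $c$.*

*Proof.* Multiplication by $y$ is injective on $H^i$ for $0\le i<k$, and surjective onto $H^j$ for $k\le j<2k$. Within the given range, powers of $x$ identify the maps $y:H^i\to H^{i+|y|}$ for values of $i$ that are congruent mod $k$. ∎

**Lemma 3.** *If $y\in S_V$ is homogeneous of positive degree and $\mathcal Py\in\mathbb F[y]$, then $y$ is a scalar multiple of a power of a linear form.*

*Proof.* Assume $y\neq0$. By (S), $y=\prod v_i$. Then $\prod(1+v_i^{p-1})=\mathcal Py/y$ is a polynomial in $y$ with constant term $1$. It therefore equals $1$ in the polynomial ring $S_V/(v_1)$. So every $v_i$ is a multiple of $v_1$. ∎

Sections 3–6 prove the following statement. By Lemma 1 it implies Theorem A.

**Theorem 4.** *The conclusion of Theorem A holds for every pro-$p$ space $Y$ with $H^0Y=\mathbb F$ and periodic cohomology.*

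## 3. First reductions

Let $H=H^*Y$, and let $x\in H^k$ induce periodicity, with $k$ minimal. If $p$ is odd, then $k$ is even, since $x^2\ne0$. Put
$$N=\bigoplus_{k\nmid i}H^i.$$

Suppose two homogeneous elements of $N$ had a nonzero product of degree divisible by $k$. Cancelling powers of $x$ would give a proper factorization of $x$, contrary to Lemma 2. Hence $N$ is an ideal. Any $k$ integers have a nonempty subsum divisible by $k$, so $N^k=0$.

Thus $N$ is the nilradical and $H/N=\mathbb F[x]$. In particular, $k$ divides every period.

Nilpotent elements of $H^*BV$ of degree $k$ have zero $p$-th power. Applying (T3) to $x^p$ therefore gives a $\mathcal K$-map $H\to H^*BV$ under which $x$ has nonzero image in $S_V$. By Lemma 3, this image stays nonzero on some cyclic subgroup. After rescaling $x$, we obtain a $\mathcal K$-map
$$f:H\to P,\qquad f(x)=t^m,\qquad k=m|t|.$$

Write $m=\lambda p^a$ with $p\nmid\lambda$. The image $\mathbb F[t^m]$ of $H$ in $S_C$ is closed under $\mathcal P$, and
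$$\mathcal P(t^m)=t^m+\lambda t^{m+(p-1)p^a}+\cdots.$$
So $\lambda\mid p-1$, as shown in [K1]. It remains to bound $a$. **From now on we assume, for a contradiction, that**
$$a\ge3\ \text{ if }p=2,\qquad a\ge1\ \text{ if }p\text{ is odd}.\tag{$*$}$$

We claim that $f(N)=0$. This is clear for $p=2$. For odd $p$, the only alternative is that $f(y)=st^{j-1}$ for some $y\in N$ and $j\geq 1$. Then $f(\beta y)=t^j$, so $m\mid j$ and hence $p\mid j$. Now
$$f(\beta\mathcal P^1y)=(j-1)t^{j+p-1}\neq0$$
gives $m\mid p-1$, contrary to $(*)$.

So $N=\ker f$ is closed under the Steenrod algebra, and $R:=H/N\cong\mathbb F[t^m]$ in $\mathcal K$.

Let $\Gamma\subset\operatorname{Aut}(C)=\mathbb F^\times$ be the subgroup of order $\lambda$. It fixes $f$. An element of an $\mathbb F[\Gamma]$-module has *weight* $w\in\mathbb Z$ if $\Gamma$ acts on it as on $t^w$. Weights matter only mod $\lambda$. We write $M^{j,w}$ for the part of $M$ of degree $j$ and weight $w$. Finally, put $\tau=t^{p^a}$, which has weight $1$.

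## 4. The cohomology of the mapping space

For $M\in\mathcal U$, let $\nu:M\to P\otimes TM$ be the unit of the adjunction. It gives three natural structures, all compatible with products.

- The augmentation of $P$ gives a map $\eta:M\to TM$.
- The coproduct $\Delta$ of $P$ gives a coaction $\mu:TM\to P\otimes TM$, characterized by $(1\otimes\mu)\nu=(\Delta\otimes1)\nu$. In particular $\mu\eta=\nu$.
- The group $\Gamma$ acts on $TM$ so that $\nu(M)$ is fixed by the diagonal action. Then $\eta(M)$ is fixed and $\mu$ is equivariant.

For an $H$-module $M$ in $\mathcal U$, put
$$T_fM=\mathbb F\otimes_{(TH)^0}TM,$$
using the map $(TH)^0\to\mathbb F$ adjoint to $f$. Every element $b\in(TH)^0$ satisfies $b^p=b$, so all $(TH)^0$-modules are flat and $T_f$ is exact. The three structures pass to $T_fM$. By adjunction:

**(U)** A $\mathcal U$-map $\varphi:T_fM\to J$ with $(1\otimes\varphi)\nu=0$ is zero.

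**Lemma 5.** *We have $T_fR=\mathbb F[u]$, where $u$ has weight $1$ and $u\mapsto\tau$ is a $\mathcal K$-isomorphism onto $\mathbb F[\tau]$. Moreover,*
$$\eta(x)=u^\lambda,\qquad\mu(u)=\tau\otimes1+1\otimes u.$$

*Proof.* By exactness, $TR\subset T\mathbb F[t]=\prod_c\mathbb F[t]$. The factors lying over $f$ are those with $c^m=1$, that is, $c\in\Gamma$. Since $\Gamma$ fixes $R$, the projections of $TR$ to these factors differ only by rescaling $t$. Hence $T_fR$ embeds in the factor $c=1$.

Its image is the unstable subalgebra generated by the right-hand coefficients of
$$\nu(x)=(\tau\otimes1+1\otimes\tau)^\lambda.$$
This subalgebra is $\mathbb F[\tau]$, since $p\nmid\lambda$. The formulas follow, and invariance of $\nu(x)$ gives the weight. ∎

The next lemma is a form of the algebraic Smith theory of Dwyer and Wilkerson [DW].

**Lemma 6.** *Let $J\in\mathcal U$ vanish in high degrees. Let $L\subset P\otimes J$ be a graded $P$-submodule closed under the Steenrod algebra. Then its saturation*
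$$L'=\{e: t^ie\in L\text{ for some }i\}$$
*equals $P\otimes J'$ for a Steenrod submodule $J'\subset J$.*

*Proof.* Any given Steenrod operation commutes with multiplication by $t^{p^i}$ for large $i$. So $L'$ is closed under the Steenrod algebra.

Choose $r$ so large that the following operations vanish on $J$ for degree reasons: the Milnor basis elements indexed by $(0,\dots,0,j)$, with $j\ge1$ in position $r$, and, for odd $p$, the Milnor primitive $Q_r$. By the Cartan formula, they act on $P\otimes J$ as $t^{jp^r}\partial^{(j)}\otimes1$ and $t^{p^r}\partial_s\otimes1$. Here
$$\partial^{(j)}(s^\epsilon t^i)=\binom ij s^\epsilon t^{i-j},\qquad \partial_s(s^\epsilon t^i)=\epsilon t^i.$$
Since $L'$ is saturated, it is closed under all $\partial^{(j)}$ and $\partial_s$.

Write a homogeneous $e\in L'$ as $\sum b_i\otimes e_i$, where $b_i$ is the monomial of degree $i$ in $P$. Let $i$ be maximal with $e_i\ne0$. One of the operators $\partial^{(j)}$ or $\partial_s\partial^{(j)}$ sends $b_i$ to $1$ and kills all lower monomials. So $1\otimes e_i\in L'$. Subtract $b_i\otimes e_i$ and repeat. This proves the lemma with $J'=\{e:1\otimes e\in L'\}$. ∎

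**Lemma 7.** *Let $M$ be an $R$-module in $\mathcal U$, generated over $R$ in degrees at most $d$. Let $\pi:T_fM\to G:=T_fM/uT_fM$ be the projection, and put $\kappa=(1\otimes\pi)\mu$.*

1. *$T_fM$ is free over $\mathbb F[u]$. The map $\kappa$ induces an isomorphism $P\otimes_{\mathbb F[u]}T_fM\to P\otimes G$, where $u$ acts on $P$ as $\tau$.*
2. *Let $\mathrm{pr}:P\to\mathbb F[\tau]$ be the projection killing all other monomials. Then $(\mathrm{pr}\otimes1)\kappa:T_fM\to\mathbb F[\tau]\otimes G$ is bijective.*
3. *Every $b\in(T_fM)^\Gamma$ satisfies $\eta(x)^rb\in\eta(M)$ for some $r$.*

*Proof.* Parts (1) and (2) use the coaction argument of Broto and Henn [BH]. We have $\kappa(ub)=\tau\kappa(b)$ and
$$\kappa(b)\in1\otimes\pi(b)+P^{>0}\otimes G^{<|b|}.$$
Homogeneous lifts of a basis of $G$ generate $T_fM$ over $\mathbb F[u]$. By triangularity, $\kappa$ sends them to a $P$-basis of $P\otimes G$. Likewise $(\mathrm{pr}\otimes1)\kappa$ sends them to an $\mathbb F[\tau]$-basis of $\mathbb F[\tau]\otimes G$. Since $\mathrm{pr}$ is $\mathbb F[\tau]$-linear, (1) and (2) follow.

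For (3), let $L\subset P\otimes G$ be the $P$-span of $\kappa\eta(M)=(1\otimes\pi)\nu(M)$. It is closed under the Steenrod algebra. Since $\kappa\eta(xy)=t^m\kappa\eta(y)$, it is generated over $P$ in degrees at most $d$. So $L\subset P\otimes G^{\le d}$.

Fix $i$ and put $J=G/G^{>i}$. By Lemma 6, the image of $L$ in $P\otimes J$ has saturation $P\otimes J'$, and necessarily $J'\subset J^{\le d}$. By (U), the surjection $T_fM\to J/J'$ is zero. So $J'=J$.

As $i$ was arbitrary, $G^{>d}=0$. Taking $i=d$ now shows that $(P\otimes G)/L$ is $t$-power torsion. By (1), this quotient is
$$P\otimes_{\mathbb F[u]}\bigl(T_fM/\mathbb F[u]\eta(M)\bigr).$$
Since $P$ is free over $\mathbb F[\tau]$, the module $T_fM/\mathbb F[u]\eta(M)$ is $u$-power torsion.

So if $b$ is invariant, then $u^{\lambda r}b\in\mathbb F[u]\eta(M)$ for some $r$. Taking weight-zero parts gives $u^{\lambda r}b\in\mathbb F[u^\lambda]\eta(M)=\eta(M)$. ∎

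Now put
$$A=T_fH,\qquad A_i=T_f(N^i),\qquad M_i=N^i/N^{i+1}.$$
The $A_i$ are ideals and subcomodules of $A$, with $A_1A_i\subset A_{i+1}$ and $A_k=0$. We have $A_i/A_{i+1}=T_fM_i$, and in particular $A/A_1=\mathbb F[u]$.

Each $M_i$ is generated over $R$ in degrees at most $ik$, so Lemma 7 applies to it. Put $G_i=T_fM_i/uT_fM_i$. Lift $u$ to a homogeneous element of $A$ of weight $1$, again denoted $u$.

Let $\varepsilon:A\to A^0=\mathbb F$ be the augmentation, and put $\rho=(1\otimes\varepsilon)\mu:A\to P$. The subcomodule $A_1$ vanishes in degree zero, so $\rho(A_1)=0$. Therefore
$$\rho(u)=\tau,\qquad\rho(A)=\mathbb F[\tau].\tag{1}$$

The next result is where we use that periodicity begins in degree zero.

**Proposition 8.** *For every $i$, we have $G_i^{j,w}=0$ whenever $w\ge1$ and $j\ge w|u|$.*

*Proof.* Both $u$ and $\eta(x)$ act injectively on each $A_i/A_{i+1}$, and hence on $A$. It also follows that $A/uA$ has a filtration with quotients $G_i$. So it suffices to prove $A^{j,w}\subset uA$.

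We first show that $A^\Gamma=\eta(H)$. Let $b\in A^\Gamma$ be homogeneous. Applying Lemma 7(3) successively along the filtration gives $\eta(x)^rb=\eta(h)$ for some $r$ and some $h\in H^{|b|+rk}$. By periodicity, $h=x^rh'$. Cancelling gives $b=\eta(h')$.

In particular $u^\lambda\in\eta(H^k)$, and reduction mod $A_1$ shows that $u^\lambda=\eta(x)$.

Now let $b\in A^{j,w}$ with $w\geq1$ and $j\ge w|u|$. Lowering $w$ by multiples of $\lambda$, we may assume $1\le w\le\lambda$. Then $u^{\lambda-w}b$ is invariant, of degree at least $\lambda|u|=k$. So
$$u^{\lambda-w}b=\eta(xh)=u^\lambda\eta(h)$$
for some $h\in H$. Hence $b=u^w\eta(h)\in uA$. ∎

## 5. The quotient by $BC$

By (T2), the restriction of $f$ to $H^*Y_\alpha$ determines a component $Z_\alpha$ of $\operatorname{Map}(BC,Y_\alpha)$. These components form an inverse system of connected $p$-finite spaces, and $\varinjlim H^*Z_\alpha=A$.

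The simplicial abelian group $BC$ acts on $Z_\alpha$ by translation in the source, and $\Gamma$ acts compatibly through automorphisms of the source. In the colimit, these actions induce $\mu$ and the $\Gamma$-action of Section 4. The orbit maps $BC\to Z_\alpha$ induce $\rho$.

Let $W_\alpha$ be the Borel construction for the $BC$-action. It is $p$-finite, and there is a fibre sequence
$$BC\longrightarrow Z_\alpha\longrightarrow W_\alpha\longrightarrow K:=K(C,2).$$
Put $H^*W=\varinjlim H^*W_\alpha$ and $\mathfrak a=\ker(H^*K\to H^*W)$.

The fundamental class $q\in H^2K$ generates $H^*K$ as an unstable algebra. Define an ordinary ideal $I\subset H^*K$ by
$$I=(q,Sq^1q)\ \text{ if }p=2,\qquad I=(q)\ \text{ if }p\text{ is odd}.$$

**Proposition 9.** *Every homogeneous element of $H^*K$ of positive degree has a power in $I+\mathfrak a$.*

*Proof.* Let $g:H^*W\to H^*BV$ be a $\mathcal K$-map. We also write $g$ for its composite with $H^*K\to H^*W$. Let
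$$1\to C\to E\to V\to1$$
be the central extension with class $g(q)$.

*Step 1: every element of order $p$ in $E$ is central.*

We have $\mathcal Pu\in\mathbb F[u]+A_1$, and $A_1$ is nilpotent. So for some $\alpha$, the class $u$ comes from a class $u_\alpha\in H^*Z_\alpha$ such that $\mathcal Pu_\alpha$ is a polynomial in $u_\alpha$ plus a nilpotent element.

By (T2), the restriction of $g$ to $H^*W_\alpha$ is induced by a map $BV\to W_\alpha$. Pulling back $Z_\alpha\to W_\alpha$ gives a map $BE\to Z_\alpha$ whose restriction to $BC$ is an orbit map. Let $y\in H^*BE$ be the pullback of $u_\alpha$. By (1), $y|_C=\tau$.

Call an element $h\in E$ of order $p$ *null* if $y|_{\langle h\rangle}=0$. Conjugates of null elements are null, because inner automorphisms act trivially on $H^*BE$.

Let $h\notin C$ have order $p$. By Lemma 3, the restriction of $y$ to $C\times\langle h\rangle$ is, modulo nilpotents, a nonzero multiple of $v^{p^a}$. Here $v$ is a linear form that is nonzero on $C$. So the coset $hC$ contains exactly one null element, namely the one in $\ker v$.

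Conjugation preserves $hC$, because $V$ is abelian. The unique null element of $hC$ is therefore central, and so is $h$.

*Step 2: if $p$ is odd, then $g(\beta q)=0$.*

Since $[E,E]\subset C$ and $p$ is odd, $h\mapsto h^p$ is a homomorphism $E\to C$. Its kernel has index at most $p$ and is central by Step 1. Hence $E$ is abelian. Its extension class $g(q)$ is then the Bockstein of a class of degree one, so $g(\beta q)=0$.

*Step 3: if $p=2$, then $g(Sq^2Sq^1q+q\,Sq^1q)=0$.*

Viewed as a quadratic form on $V$, the class $g(q)$ sends a vector to the square of a lift in $E$. Its polar form is the commutator. By Step 1, the zeros of $g(q)$ lie in the radical of the polar form. So they form a subspace $V_0$, and $g(q)$ descends to a form on $V/V_0$ with no nontrivial zero.

By the Chevalley–Warning theorem, $\dim V/V_0\le2$. Hence $g(q)$ is $0$, $v_1^2$ or $v_1^2+v_1v_2+v_2^2$. In the first two cases $Sq^1g(q)=0$. In the third, $Sq^1g(q)=v_1^2v_2+v_1v_2^2$ and
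$$Sq^2Sq^1g(q)=v_1^4v_2+v_1v_2^4=g(q)\,Sq^1g(q).$$

*Step 4: conclusion.*

Let $\mathfrak b\subset H^*K$ be the intersection of the kernels of all the maps $g$, over all $V$. It is an ideal closed under the Steenrod algebra.

Consider the subalgebra of $H^*K/\mathfrak b$ generated by $q$, together with $Sq^1q$ if $p=2$. By Steps 2 and 3 it is closed under the Steenrod algebra, so it is all of $H^*K/\mathfrak b$. Thus $H^{>0}K=I+\mathfrak b$.

By (T3) applied to $H^*W$, every homogeneous element of $\mathfrak b$ has a power in $\mathfrak a$. The proposition follows. ∎

## 6. The second-order class

Let $\Lambda=H_*BC$ be the Pontryagin ring. Let $\gamma_j$ be dual to $t^{p^j}$ and, for odd $p$, let $\sigma$ be dual to $s$. Then $\Lambda$ is the tensor product of the algebras $\mathbb F[\gamma_j]/(\gamma_j^p)$ for $j\ge0$ and, for odd $p$, an exterior algebra on $\sigma$. All these generators have weight $-1$.

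The normalized chain algebra $C_*BC$ is the bar construction on $\mathbb F[C]$ with the shuffle product. It is strictly graded-commutative, and its homogeneous elements of positive degree have zero $p$-th power. Choosing cycles of weight $-1$ that represent the generators therefore gives a $\Gamma$-equivariant quasi-isomorphism of differential graded algebras $\Lambda\to C_*BC$.

It follows that
$$D=\varinjlim C^*Z_\alpha$$
is a differential graded $\Lambda$-module with a compatible $\Gamma$-action. Its cohomology is $A$, with the $\Lambda$-action dual to $\mu$. The constants give a map of $\Lambda$-modules $\mathbb F\to D$.

Put
$$\gamma=\gamma_{a-1},\qquad n=|\gamma|=|u|/p,$$
$$\Lambda_0=\mathbb F[\gamma]/(\gamma^p),\qquad\Lambda_+=\bigotimes_{j\ge a}\mathbb F[\gamma_j]/(\gamma_j^p),\qquad\Lambda'=\Lambda_0\otimes\Lambda_+.$$
By $(*)$, we have $n\ge4$ if $p=2$ and $n\ge2$ if $p$ is odd.

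For a $\Lambda'$-module $M$, write $h(M)=\operatorname{Ext}_{\Lambda'}(M,D)$. We regard $\Lambda_0$-modules as $\Lambda'$-modules through the augmentation of $\Lambda_+$. The constants induce
$$\iota:\operatorname{Ext}_{\Lambda'}(\mathbb F,\mathbb F)\to h(\mathbb F).$$

**Lemma 10.** *For every homogeneous $\ell\in\operatorname{Ext}_{\Lambda'}(\mathbb F,\mathbb F)$ of positive degree, there is an $r$ with $\iota(\ell^r)=0$.*

*Proof.* By (M), $H^*K=\operatorname{Ext}_\Lambda(\mathbb F,\mathbb F)$. The restriction
$$\mathrm{res}:H^*K\to\operatorname{Ext}_{\Lambda'}(\mathbb F,\mathbb F)$$
is a surjective ring homomorphism, because $\Lambda'$ is an algebra retract of $\Lambda$. Its target vanishes in degrees $1,\dots,n$, so $\mathrm{res}(I)=0$.

An element of $\mathfrak a$ dies in $H^*W_\alpha=\operatorname{Ext}_\Lambda(\mathbb F,C^*Z_\alpha)$ for some $\alpha$. So $\iota\circ\mathrm{res}$ kills $\mathfrak a$. Now lift $\ell$ to $H^*K$ and apply Proposition 9. ∎

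**Lemma 11.** *We have $h(\Lambda_0)^{j,w}=0$ whenever $w\ge1$ and $j\ge wpn$.*

*Proof.* By change of rings, $h(\Lambda_0)=\operatorname{Ext}_{\Lambda_+}(\mathbb F,D)$. The bar resolution gives a $\Gamma$-equivariant spectral sequence
$$\operatorname{Ext}_{\Lambda_+}(\mathbb F,A)\Longrightarrow h(\Lambda_0).$$
It converges because $D$ vanishes in negative degrees, so each total degree involves only finitely many bar degrees.

The graded dual of $\Lambda_+\subset\Lambda$ is $\mathrm{pr}:P\to\mathbb F[\tau]$. So Lemma 7(2) says that the $\Lambda_+$-linear map
$$T_fM_i\longrightarrow\operatorname{Hom}_{\mathbb F}(\Lambda_+,G_i),\qquad b\longmapsto\bigl(\theta\mapsto\pi(\theta b)\bigr)$$
is an isomorphism. Thus $A$ has a finite filtration with coinduced quotients.

Consequently $\operatorname{Ext}_{\Lambda_+}(\mathbb F,A)$ is concentrated in bar degree zero, where it has an equivariant filtration with quotients $G_i$. The lemma follows from Proposition 8, since $|u|=pn$. ∎

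**Proof of Theorem 4.** Put $J=\Lambda_0/(\gamma^{p-1})$. Suppressing shifts in degree and weight, there are exact sequences
$$0\to\mathbb F\xrightarrow{\gamma^{p-1}}\Lambda_0\to J\to0,\qquad 0\to J\xrightarrow{\gamma}\Lambda_0\to\mathbb F\to0.$$
Their splice is a class $\ell\in\operatorname{Ext}_{\Lambda'}(\mathbb F,\mathbb F)$ of total degree $pn+2$. It is the second-order class of the relation $\gamma\cdot\gamma^{p-1}=0$.

Since $\gamma$ has weight $-1$ and $\lambda\mid p-1$, the long exact sequences contain
$$h(\Lambda_0)^{j+(p-1)n,\,w}\longrightarrow h(\mathbb F)^{j,\,w}\xrightarrow{\ \delta\ }h(J)^{j+(p-1)n+1,\,w},\tag{2}$$
$$h(\Lambda_0)^{j+n,\,w+1}\longrightarrow h(J)^{j,\,w}\xrightarrow{\ \delta'\ }h(\mathbb F)^{j+n+1,\,w+1}.\tag{3}$$

Put $e_r=\iota(\ell^r)$. Then
$$e_r\in h(\mathbb F)^{r(pn+2),\,r},\qquad e_{r+1}=\pm\delta'\delta e_r.$$
We show in three steps that every $e_r$ is nonzero.

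*First, $\delta e_0\ne0$.* Otherwise, by (2), $e_0$ comes from $h(\Lambda_0)$ in degree $(p-1)n$. Pull back along $\Lambda'\to\Lambda_0$ and $\Lambda'\to\mathbb F$, and use $h(\Lambda')=A$. Since $e_0$ pulls back to $1\in A$, we obtain $b\in A^{(p-1)n}$ with $\gamma^{p-1}b=1$. But
$$\gamma^{p-1}b=\langle\gamma^{p-1},\rho(b)\rangle=0,$$
because by (1) the image of $\rho$ lies in degrees divisible by $pn$. This is a contradiction.

*Second, if $r\ge0$ and $\delta e_r\ne0$, then $e_{r+1}\ne0$.* Apply (3) with $j=r(pn+2)+(p-1)n+1$ and $w=r$. The group on the left has degree $(r+1)pn+2r+1$ and weight $r+1$. It vanishes by Lemma 11.

*Third, if $r\ge1$ and $e_r\ne0$, then $\delta e_r\ne0$.* Apply (2) with $j=r(pn+2)$ and $w=r$. The group on the left has degree greater than $rpn$ and weight $r$. It vanishes by Lemma 11.

Hence $\iota(\ell^r)\ne0$ for all $r$, contradicting Lemma 10. So $(*)$ is false. For $p=2$ we get $k=2^a\le4$, and for odd $p$ we get $k=2\lambda$ with $\lambda\mid p-1$. This proves Theorem 4 and Theorem A. ∎

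## 7. Finite ranges and manifolds

**Proof of Theorem B.** Put $g=g_p(k)$, and assume $c\ge2k$. Since $H^kX$ is one-dimensional, Lemma 2 reduces the claim to finding $y\in H^gX$ with $y^{k/g}\ne0$.

Suppose there are spaces $X_i$ with no such $y$, in which a class of degree $k$ induces periodicity through degree $c_i$, where $c_i\to\infty$. Apply Lemma 1 with a nonprincipal ultrafilter. The resulting pro-$p$ space has $H^0=\mathbb F$, and its cohomology has period $k$ in all degrees.

Its minimal period divides $k$ by Section 3, and hence divides $g$ by Theorem 4. So the ultraproduct contains a class $y$ of degree $g$ with $y^{k/g}\ne0$. The same then holds in some $H^*X_i$, a contradiction. ∎

Suppose a closed connected $\mathbb F$-orientable manifold $M^n$ is $k$-periodic mod $p$ via $x$, with $n\ge2k$. If $x=0$, then $M$ is a mod $p$ homology sphere. Otherwise Poincaré duality shows that $x$ induces periodicity through degree $n$, so Theorem B applies for large $n$.

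**Proof of Corollary C.** We follow the deduction outlined in [K1, §6]. Assume $M$ is not a mod $2$ homology sphere. By Theorem B, some class of degree dividing $4$ induces periodicity through degree $n$. Choose such a class $y$ of least degree.

Since $H^1=0$, we have $|y|\ne1$. If $|y|=2$, we get the ring of $\mathbb{CP}^{n/2}$.

Let $|y|=4$. Then $H^5=H^{n-1}=0$, and $H^2\cdot H^2=0$ by Lemma 2. There are four cases.

- If $n\equiv0\bmod4$, then $H^3\cong H^{n-1}=0$. Duality and $H^2\cdot H^2=0$ give $H^2=0$. We get the ring of $\mathbb{HP}^{n/4}$.
- If $n\equiv1\bmod4$, then $H^0\cong H^{n-1}=0$, which is impossible.
- If $n\equiv3\bmod4$, then $H^2\cong H^{n-1}=0$ and $H^3\cong H^n=\mathbb F$. We get the ring of $S^3\times\mathbb{HP}^{(n-3)/4}$.
- If $n\equiv2\bmod4$, then $H^2=\mathbb Fz$ with $z^2=0$. We get the ring of $S^2\times\mathbb{HP}^{(n-2)/4}$, provided $H^3=0$.

Suppose $H^3\ne0$ in the last case. Duality and periodicity give $v,v'\in H^3$ with $vv'=yz$. On $H^3$, both $Sq^2$ and $Sq^3=Sq^1Sq^2$ vanish, because $H^5=0$. So classes of degree three have zero square, and $Sq^4(vv')=0$ by the Cartan formula.

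On the other hand, $Sq^1y=0$ and $Sq^2y=\epsilon yz$ for some $\epsilon\in\mathbb F$. Hence $Sq^3y=\epsilon y\,Sq^1z$, and
$$Sq^4(yz)=y^2z+\epsilon y(Sq^1z)^2=y^2z.$$
This is nonzero for $n\geq 10$, a contradiction. ∎

**Proof of Corollary D.** Let $L_1,L_2$ be the submanifolds, of codimensions $k_1,k_2$. By Wilking's connectedness theorem [W, Theorem 2.1], the inclusion $L_2\to M$ is $(n-2k_2+1)$-connected, and $L_1\cap L_2\to L_2$ is $(n-k_1-k_2)$-connected. In particular, $L_2$ and $L_1\cap L_2$ are simply connected.

By Poincaré duality, the class dual to $L_1\cap L_2$ makes $L_2$ $k_1$-periodic mod $p$ [W, Lemma 2.2]. Since $H^jM\cong H^jL_2$ for $j\le n-2k_2$, this class lifts to some $x\in H^{k_1}M$. Multiplication by $x$ is surjective on $H^0M$ and bijective on $H^iM$ for $0<i\le n-2k_2-k_1$.

This range contains all $0<i\le(n-k_1)/2$, because $k_1+4k_2\le n$. The multiplication maps in degrees $i$ and $n-k_1-i$ are dual to each other. So $M$ is $k_1$-periodic mod $p$.

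Part (1) now follows from Corollary C. For part (2), suppose $M$ is not a mod $p$ homology sphere. By Theorem B, a class of degree $2$ induces periodicity through degree $n$. Since $n$ is odd, $H^nM\cong H^1M=0$, which is absurd. ∎
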